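\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbf P}
\newcommand{\sD}{\mathsf D}
\newcommand{\sj}{\mathsf j}
\newcommand{\sa}{\mathsf a}
\newcommand{\ve}{\varepsilon}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\curl}{\operatorname{curl}}

\title{The Renormalized Electron Mass at Arbitrary Coupling:\\
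Convexity of the Mass Shell up to Momenta of Order $\alpha^{3/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E_P$ be the energy of a dressed spinless electron of momentum $P$ in
nonrelativistic QED, with a fixed ultraviolet cutoff and no infrared cutoff. For every
value of the coupling constant $\alpha$ we prove that $E_P$ has a Lipschitz continuous
Hessian, comparable to $(1+\alpha)^{-1}$, on a ball of radius $c(1+\alpha)^{3/4}$. The
exponent $3/4$ is optimal: if the cutoff is large, then $E_P$ fails to be convex on a
ball of radius $C\alpha^{3/4}$ for all large $\alpha$.
\end{abstract}

\section{The problem, the model, and the plan of the proof}

A nonrelativistic electron coupled to the quantized radiation field has a conserved total
momentum $P$. The lowest energy at momentum $P$ is a radial function $E_P$, and its
curvature defines the renormalized mass
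\[
m_r(|P|)=\Big[\frac{\partial^2E_P}{(\partial|P|)^2}\Big]^{-1}.
\]
Photons are massless, so $E_P$ is not an isolated eigenvalue, and even the existence of
this derivative is an infrared problem. Its positivity says that different momenta
travel at different velocities, and this is needed in scattering theory \cite{CFP}.

Fr\"ohlich and Pizzo \cite{FP} proved that for small $\alpha$ the second derivative
exists on the ball $|P|<\frac13$, is H\"older continuous and positive there, and is the
limit of the second derivatives of the energies $E^\sigma_P$ with infrared cutoff
$\sigma$. We ask on how large a ball these statements hold when $\alpha$ is arbitrary.

\medskip\noindent\emph{Main results}

\noindent Let the ultraviolet cutoff $\Lambda>0$ be fixed.

\noindent 1) For all $\alpha\ge0$, the function $E_P$ has a Lipschitz continuous Hessian on a
ball of radius $c(1+\alpha)^{3/4}$. There $m_r(|P|)/(1+\alpha)$ lies between two
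positive constants. All constants depend on $\Lambda$ only.

\noindent 2) On the same ball, $\nabla^2E^\sigma_P\to\nabla^2E_P$ uniformly as $\sigma\to0$.

\noindent 3) If $\Lambda$ is large enough, then for all large $\alpha$ convexity breaks down at
momenta of order $\alpha^{3/4}$. The velocity there is only $O(\alpha^{-1/4})$. Thus the
mass shell need not be convex even for a slowly moving electron.

\medskip
Earlier regularity results concern weak coupling. The point $P=0$ was treated in
\cite{BCFS}, and a ball of momenta in \cite{Ch} and \cite{FP}. See \cite{KM} for the
semi-relativistic model and \cite{AH} for analyticity in the Nelson model. At arbitrary
coupling it is known that the fiber $P=0$ has a unique ground state \cite{Hi,HS}.
Futakuchi \cite{Fu} has recently proved lower bounds on the mass at $P=0$ for all
$\alpha$, defining it by a $\limsup$. At fixed cutoff his bound grows like
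$\sqrt\alpha$, and he leaves open the true rate and the finiteness of the mass for all
$\alpha$. Result 1) answers both questions. For the energy--momentum relation of the
strongly coupled polaron, see \cite{BrS}.

We use several ideas of other authors. Coherent infrared representations and the
removal of an infrared regularization scale by scale come from \cite{Pi,CF,FP}. The
compactness argument in Section III follows \cite{GLL,HS,HHS}. Lemma \ref{L:mass} is
close in spirit to the bound on the diffusion constant in \cite{BS}. Reading off the
position of the particle from the field configuration is a device used in \cite{BrS,Fu}.

Two things are not proved here. The constant $c$ is not explicit, so we obtain the
particular ball $|P|<\frac13$ for small and for large $\alpha$, but not for the values in
between. Also, we do not decide whether 3) holds for small $\Lambda$.

\subsection{Definition of the model}

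\emph{Hilbert space and units.} We set $\hbar$, the speed of light and the bare mass equal
to $1$. Let $\cF$ be the Fock space over $\mathfrak h=L^2(\RR^3\times\mathbb Z_2)$. The
label $k$ includes the polarization. By Fourier transformation and a choice of real
polarization vectors $\vec\epsilon_k$, we identify $\mathfrak h$ with the space of
divergence-free $L^2$ vector fields. We write $\omega=|k|$, $H^f=\dG(\omega)$ and
$P^f=\dG(k)$.

\smallskip\noindent\emph{Hamiltonian.} As in \cite{FP}, for $0\le\sigma<\Lambda/2$,
\[
H^\sigma_P=\tfrac12v^2+H^f,\qquad
v=P-P^f+\alpha^{1/2}\int_{\sigma<|k|\le\Lambda}\frac{dk}{\sqrt{|k|}}\,
\vec\epsilon_k(a_k^*+a_k),
\]
and $E^\sigma_P=\inf\operatorname{spec}H^\sigma_P$, $E_P=E_P^0$. In Sections II--IV we omit
the superscript $\sigma$.

\smallskip\noindent\emph{Field variables.} For real vector fields $f$ put
\[
A(f)=2^{-1/2}(a^*+a)(\omega^{-1/2}f),\qquad \Pi(f)=2^{-1/2}i\,(a^*-a)(\omega^{1/2}f),
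\]
and extend complex linearly. Then $[A(f),\Pi(f')]=i\la f,f'\ra$, with the bilinear
pairing. The classical symbols of $H^f$ and $P^f_j$ are
$\frac12\|\Pi\|^2+\frac12\|\omega A\|^2$ and $-\la\Pi,\partial_jA\ra$. Let $u_1,u_2,u_3$
be the orthonormal even fields whose Fourier transforms are positive multiples of
$1_{\sigma<|k|\le\Lambda}(\mathbf e_j-kk_j/k^2)$. Write $f_j[x]=\la u_j(\cdot-x),f\ra$,
and define $A[x]$, $\Pi[x]$ in the same way. Then
\[
v=P-P^f+gA[0],\qquad g^2=\tfrac{16\pi}9\,\alpha(\Lambda^3-\sigma^3).
\]
With $X\circ Y=\frac12(XY+YX)$ and $\sD_jX=i[v_j,X]$ we have
$i[H_P,X]=v_j\circ\sD_jX+i[H^f,X]$, and
\begin{equation}\label{comm}
\begin{aligned}
\sD_jA(f)&=-A(\partial_jf),&\sD_j\Pi(f)&=-gf_j[0]-\Pi(\partial_jf),\\
i[H^f,A(f)]&=\Pi(f),& i[H^f,\Pi(f)]&=-A(\omega^2f).
\end{aligned}
\end{equation}
Finally $[a_k,A[x]]=U_ke^{-ik\cdot x}$, where $k\cdot U_k=0$ and $|U_k|\le C|k|^{-1/2}$.

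\smallskip\noindent\emph{Coherent representations.} We shall substitute $a_k=a^0_k+\beta_k$,
where $a_k^0$ are Fock operators, $\beta$ is supported in $|k|\le\Lambda$, and
$\int|k||\beta_k|^2<\infty$. This does not change $E_P$. Indeed, the substitution is
unitary if $\beta\in L^2$, and removing the part of $\beta$ near $k=0$ is a perturbation
of arbitrarily small relative form bound. We write $A=A^0+A_*$, $\Pi=\Pi^0+\Pi_*$ and
$H^0=\dG(\omega)$. From now on $\dG$ refers to $a^0$, while $H^f$ and $P^f$ are built
from $a$.

\smallskip\noindent\emph{Notation.} Repeated indices are summed, and
$\la X\ra_\phi=\la\phi,X\phi\ra$. The letter $\Phi$ stands for any \emph{linear field}
$a^{0*}(f)+a^0(f')+z$ with $f,f'$ supported in $|k|\le\Lambda$ and
$\|\omega^{-1/2}f\|+\|\omega^{-1/2}f'\|+|z|\le C$. Thus
$\|\Phi\phi\|\le C\|(H^0+1)^{1/2}\phi\|$. The space of smooth vectors of $\dG(1+\omega)$
is $\cD$.

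\subsection{Outline of the proof}

We parametrize by the velocity $w$ and study the Legendre transform
\[
L(w)=\sup_P\,(w\cdot P-E_P),\qquad K(P)=H_P-w\cdot P+L(w)\ge0 .
\]
Section II gives a criterion for $L$ to have a nondegenerate second order expansion at
$w$. We add an energy $\mu$ to suitably dressed soft photons. Positivity of $K$ in all
fibers implies that lowering $\mu$ moves the low spectrum by only $O(\mu^2)$, so that a
gap of order $\mu$ at one scale persists at all smaller scales. No small coupling
constant is involved.

Section III verifies the criterion for bounded $g$. The main work, in Section IV, is to
verify it uniformly as $g\to\infty$. In this limit the electron oscillates about the
center of its photon cloud with amplitude $g^{-1/2}$ and velocity $g^{1/2}$. The cloud
has amplitude $|P|/g$, and its variation across the oscillation contributes $|P|/g$ to
$v$. The two velocities are comparable when $|P|\sim g^{3/2}\sim\alpha^{3/4}$. Section V
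deduces the following statements.

\begin{theorem}\label{T1}
For every $\Lambda>0$ there are $c,C,\sigma_0>0$ with the following property. For all
$\alpha\ge0$ and $0\le\sigma\le\sigma_0$, the function $E^\sigma$ is twice
differentiable on $\mathcal S_\alpha=\{|P|<c(1+\alpha)^{3/4}\}$, and for
$P,P'\in\mathcal S_\alpha$
\[
\frac c{1+\alpha}\le\nabla^2E^\sigma_P\le\frac C{1+\alpha},\qquad
|\nabla^2E^\sigma_P-\nabla^2E^\sigma_{P'}|\le\frac{C\,|P-P'|}{(1+\alpha)^{3/2}}.
\]
For small $\alpha$ the same holds on $\{|P|\le\frac13\}$.
\end{theorem}

\begin{corollary}\label{C1}
As $\sigma\to0$, $\nabla^2E^\sigma\to\nabla^2E$ uniformly on these balls. As
$\alpha\to0$, $\nabla^2E^\sigma_P\to1$ uniformly in $|P|\le\frac13$ and
$\sigma\le\sigma_0$.
\end{corollary}

\begin{theorem}\label{T2}
There is $\Lambda_1$ such that for every $\Lambda\ge\Lambda_1$ there are $C,\alpha_1$ with
the following property. If $\alpha\ge\alpha_1$, then $E_P$ is not convex on
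$\{|P|<C\alpha^{3/4}\}$. Its Lipschitz constant on this ball is $O(\alpha^{-1/4})$.
\end{theorem}

\noindent\textbf{Convention.} In Sections II--IV, $\Lambda$ is fixed and $(\alpha,\sigma,w)$
runs through a \emph{sequence} with
\begin{equation}\label{seq}
\sigma\to0,\qquad |w|\le\tfrac12,\qquad g|w|^2\to0 .
\end{equation}
Limits and $o(\cdot)$ refer to this sequence. Constants $c,C>0$ are independent of the
member of the sequence and of $P$. Finitely many members may always be discarded.

\section{An infrared criterion}

Put $\epsilon_k=|k|-w\cdot k$. We have
$H_P-w\cdot P=\frac12v^2-w\cdot v+H^f-w\cdot P^f+gw\cdot A[0]$. Moreover
$-L(w)\le E_0\le C(1+g)$: for $g\geq1$, test $H_0$ with the vacuum squeezed by
$A[0]\to g^{-1/2}A[0]$, $\Pi[0]\to g^{1/2}\Pi[0]$. Since
$\pm gw\cdot A[0]\le\frac14H^f+Cg^2w^2$, it follows that
\begin{equation}\label{crude}
v^2+H^f\le C(K+1+g).
\end{equation}

Suppose we are given a coherent representation, a vector $P_*$, a number $\bar g\ge1$,
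and complex vector fields $T_k$, $|k|\le\Lambda/4$. The $T_k$ are to lie in a fixed
finite-dimensional space of fields with Fourier support in the shell
$\Lambda/2\le\omega\le\Lambda$, and to satisfy $\|T_k\|\le C|k|^{-1/2}$. Then the
operators $d_k=a_k^0+i\Pi(T_k)$ obey the canonical commutation relations. Define
\[
r_k=d_kK(P)-(K(P-k)+\epsilon_k)d_k,\qquad
N_\mu=\int_{|k|\le4\mu}d_k^*d_k,\qquad K_\mu(P)=K(P)+\mu N_\mu .
\]
The operator $K_\mu(P)$ is essentially self-adjoint on $\cD$. Indeed, it is nonnegative,
it changes $\mathsf L=\dG(1+\omega)$ by a bounded amount, and the part not commuting with
$\mathsf L$ is $O((\mathsf L+1)^{3/2})$. Its double commutator with a smooth cutoff
$\chi(\mathsf L/n)$ is therefore $O(n^{-1/2})$, and the IMS formula gives
$\ker(K_\mu^*+1)=0$.

Write $P=P_*+\bar gs$. Let $e_\mu(s)\le e'_\mu(s)$ be the first two min-max values of
$K_\mu(P)$, and put
\[
\ell_\mu(\tau)=\inf_s\,(e_\mu(s)-\tau\cdot s),\qquad
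\|\phi\|_1=\|(K(P)+1)^{1/2}\phi\| .
\]
Then $\ell_0(\tau)=L(w)-L(w+\tau/\bar g)+\tau\cdot P_*/\bar g$. We consider four
conditions.
\begin{itemize}
\item[(A1)] $|s|\le C(1+e_0(s))$.
\item[(A2)] There are unitaries $V_t$, $t\in\RR^3$, preserving $\cD$ and commuting with the
$d_k$, such that $V_t^*K(P+\bar gt)V_t=K(P)+t\cdot\Gamma+D(t)$. Here $D$ is quadratic in
$t$ and $0\le D(t)\le Ct^2(K(P)+1)$.
\item[(A3)] $r_k=c_k\cdot\Gamma+r_k'$, where $c_k\in\mathbb C^3$, $|c_k|\le C|k|^{-1/2}$, and
$|\la\phi',r_k'\phi\ra|\le C|k|^{1/2}\|\phi'\|_1\|\phi\|_1$.
\item[(A4)] There is $0<\nu\le\frac12$ such that for each sufficiently small $\mu>0$, eventually
along the sequence and for all $s$,
\[e'_\mu(s)\ge\nu\mu,\qquad e_\mu(s)\ge\nu\min(1,s^2)-\mu^2 .\]
\end{itemize}

\begin{proposition}\label{P:IR}
Assume {\rm(A1)--(A4)}. Then there are a vector $p$ and a matrix $M$ with $c\le M\le C$
such that
\begin{equation}\label{taylor}
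\big|L(w+\tau/\bar g)-L(w)-p\cdot\tau-\tfrac12\tau\cdot M\tau\big|\le C|\tau|^3
\qquad(|\tau|\le c).
\end{equation}
\end{proposition}

\subsection{Soft photon bound}
Here we use only (A1)--(A3). The parameters $\mu>0$ and $|\tau|\le\frac14$ are small.

\begin{lemma}\label{L:soft}
Let $\bar K(P)=K_\mu(P)-\tau\cdot s-\ell_\mu(\tau)\ge0$, and let $Q$ be its spectral
projection onto $[0,\mu/2]$. Suppose that
$\eta^2:=\mu+|\tau|+|\tau\cdot s+\ell_\mu(\tau)|\le C$. Then for unit vectors
$\phi=Q\phi$ and almost every $k$,
\[
\|d_k\phi\|\le C|k|^{-1/2}(\eta^2+|k|)^{1/2}(\mu+|k|)^{-1}.
\]
In particular $\la N_{4\mu}\ra_\phi\le C\eta^2$.
\end{lemma}

\begin{proof}
Since $K\ge0$ in every fiber, (A2) gives
\begin{equation}\label{Gamma}
\pm\Gamma_j\le Ct^{-1}(K(P)+t^2)\qquad(0<t\le C).
\end{equation}
We take $t^2=\eta^2+|k|$. By (A3),
\[
|\la\phi',r_k\phi\ra|\le C|k|^{-1/2}t^{-1}\,\|(K(P)+t^2)^{1/2}\phi'\|\,
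\|(K(P)+t^2)^{1/2}\phi\|.
\]
On $\cD$ we have $d_k\bar K(P)=\bar K_kd_k+r_k$, where
\[
\bar K_k=\bar K(P-k)+\epsilon_k-\tau\cdot k/\bar g+\mu1_{|k|\le4\mu}
\ \ge\ \bar K(P-k)+\max(\mu,|k|/4).
\]
From $K(P)+K(P-2k)=2K(P-k)+k^2$ we get $K(P)\le2K(P-k)+k^2$. Hence
$K(P)+t^2\le Ct^2(\mu+|k|)^{-1}\bar K_k$, and so
$\|\bar K_k^{-1/2}r_kQ\|\le C|k|^{-1/2}t(\mu+|k|)^{-1/2}$.

The map $\phi\mapsto(d_k\phi)$ is bounded from the form domain of $K_\mu$ to
$L^2(dk;\cF)$. As $\cD$ is a core, the weak form of the commutation relation yields
$d_k\phi=\bar K_k^{-1}(d_k\bar K(P)\phi-r_k\phi)$ for $\phi=Q\phi$. Since
$\bar K_k\ge\mu$ and $\|\bar K(P)Q\|\le\mu/2$, we may iterate:
\begin{equation}\label{pull}
d_k\phi=-\sum_{n\ge0}\bar K_k^{-n-1}r_k\bar K(P)^n\phi .
\end{equation}
The bound follows.
\end{proof}

\begin{lemma}\label{L:cmp}
{\rm(a)} $0\le\ell_\mu(0)\le C\mu^2$.

\noindent{\rm(b)} If $e_\mu(s)<\mu/2$, then $0\le e_{4\mu}(s)-e_\mu(s)\le C\mu^2$. The same
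holds for $e'$.

\noindent{\rm(c)} The infimum $\ell_\mu(\tau)$ is attained, only at points $|s|\le C$, and
$0\le\ell_\mu(\tau)-\ell_0(\tau)\le C\mu(\mu+|\tau|)$.
\end{lemma}

\begin{proof}
We have $0\le K_{4\mu}-K_\mu\le4\mu N_{4\mu}$, and we use the range of $Q$ as a trial
space for $K_{4\mu}$. Also $\ell_\mu(\tau)\downarrow\ell_0(\tau)$ as $\mu\downarrow0$,
because $\cD$ is a core. As long as $\ell_\mu(0)\le1$, Lemma \ref{L:soft} gives
$\ell_{4\mu}(0)\le\ell_\mu(0)+C\mu(\mu+\ell_\mu(0))$. Iterating upwards from arbitrarily
small $\mu$ proves (a). Thus $\eta^2\le C\mu$ for $\tau=0$, which proves (b).

The function $e_\mu(s)-\frac12\bar g^2s^2$ is concave, hence continuous. So the first
claims of (c) follow from (A1) and (a). At a minimizer $\eta^2\le C(\mu+|\tau|)$, whence
$\ell_{4\mu}(\tau)-\ell_\mu(\tau)\le C\mu(\mu+|\tau|)$. Now sum over the scales.
\end{proof}

\subsection{Proof of Proposition \ref{P:IR}}

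Let $\mu_j=4^{-j}$ and $f_j=e_{\mu_j}$ for $j\ge J$, and let $s_j$ be a minimizer of
$f_j$. We fix a small $\theta\le\nu/8$, then a small $\rho$, then a large $J$. Condition
(A4) is used only at $\mu_J$.

\smallskip\noindent\emph{Step 1: the gap.} We have $e'_{\mu_j}\ge\nu\mu_j$ for all $j\ge J$.
Indeed, $e'_{\mu_{j+1}}(s)<\nu\mu_{j+1}$ would imply
$e'_{\mu_j}(s)<\nu\mu_j/4+C\mu_j^2<\nu\mu_j$ by Lemma \ref{L:cmp}(b).

For complex $|t|\le\mu_j^{1/2}$, the form $t\cdot\Gamma+D(t)$ is bounded by
$C|t|\mu_j^{-1/2}(K_{\mu_j}+\mu_j)$, by \eqref{Gamma}. So if $f_j(s)\le\nu\mu_j/2$,
analytic perturbation theory extends $f_j$ to the complex ball of radius $c\mu_j^{1/2}$
about $s$, with $|f_j|<\nu\mu_j$ there.

\smallskip\noindent\emph{Step 2: convexity.} Let $\Omega_j=\{f_j<\theta\mu_j\}$. By Lemma
\ref{L:cmp}, $s_j\in\Omega_j$ and $\Omega_{j+1}\subset\Omega_j$. At a point of
$\Omega_j$, Step 1 applies to both $f_j$ and $f_{j+1}$. Their difference is $O(\mu_j)$ on
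the complex ball and $O(\mu_j^2)$ on the real ball. Cauchy estimates and interpolation
give
\begin{equation}\label{interp}
|\nabla^n(f_j-f_{j+1})|\le C\mu_j^{7/4-n/2}\quad\text{on }\Omega_j,\qquad n\le3 .
\end{equation}

By (A4), $|s_J|\le C\mu_J$. Compare (A4) with Taylor's formula at distance
$r\mu_J^{1/2}$ from $s_J$, using $|\nabla^3f_J|\le C\mu_J^{-1/2}$. This gives
$\nabla^2f_J\ge2\nu-Cr-C\mu_J^{1/2}r^{-2}$ on the ball of that radius. Take
$r^2=4\theta/\nu$. Then the ball contains $\Omega_J$, and $\nabla^2f_J\ge\nu$ on it. So
$\Omega_J$ is convex.

By \eqref{interp}, for all $j\ge J$ the functions $f_j$ and $f_{j+1}$ have Hessians in
$[\nu/2,C]$ on $\Omega_j$, and third derivatives bounded there by $C\mu_J^{-1/2}$. By
induction all $\Omega_j$ are convex. Since $f_{j+1}(s_j)\le C\mu_j^2$, we get
$|s_j-s_{j+1}|\le C\mu_j$. Thus there are $s_\infty$ and $M$ with
\begin{equation}\label{limits}
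s_j=s_\infty+O(\mu_j),\qquad\nabla^2f_j(s_j)=M^{-1}+O(\mu_j^{3/4}).
\end{equation}

\smallskip\noindent\emph{Step 3: Legendre transform.} We claim that for
$|\tau|\le\rho\mu_j^{1/2}$ every minimizer $s$ of $f_j(s)-\tau\cdot s$ lies in
$\Omega_j$. First,
\[
\ell_{\mu_j}(2\tau)\ge-2\tau\cdot s_j-C\rho^2\mu_j-C\mu_j^{3/2}.
\]
For $j=J$ this follows from (A4) and the boundedness of the minimizers. For $j>J$ it
follows from the claim for $j-1$, Step 2 and Lemma \ref{L:cmp}(c). Therefore
\[
f_j(s)\le2\ell_{\mu_j}(\tau)-\ell_{\mu_j}(2\tau)
\le2f_j(s_j)+C\rho^2\mu_j+C\mu_j^{3/2}<\theta\mu_j ,
\]
which proves the claim.

For these $\tau$, then, $-\ell_{\mu_j}$ is the Legendre transform of $f_j|_{\Omega_j}$.
Its third derivatives are bounded uniformly in $j$. Given a small $\tau$, choose $j$ with
$\frac12\rho\mu_j^{1/2}<|\tau|\le\rho\mu_j^{1/2}$. Lemma \ref{L:cmp} and \eqref{limits}
give $\ell_0(\tau)=-\tau\cdot s_\infty-\frac12\tau\cdot M\tau+O(|\tau|^3)$. \qed

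\section{Bounded coupling}

\begin{lemma}\label{L:mass}
For fixed $\alpha$ there is $c>0$ such that $E_P-E_0\ge c\min(1,P^2)$.
\end{lemma}

\begin{proof}
Represent $\cF$ as a Gaussian $L^2$ space in which the $\Pi(f)$ are multiplication
operators. Then $\partial=-ia$ is the real gradient,
$\la H^f\ra_\phi=\|\omega^{1/2}\partial\phi\|^2$, and $v=P+iX$ with $X$ a real first order
differential operator. For a normalized polynomial $\phi$, define real quantities
$I,I'$ by
\[
\bar\phi\,v\phi/|\phi|=I+iX|\phi|,\qquad\bar\phi\,\partial\phi/|\phi|=\partial|\phi|+iI' .
\]
Then
$\delta:=\frac12\|I\|^2+\|\omega^{1/2}I'\|^2=\la H_P\ra_\phi-\la H_0\ra_{|\phi|}
\le\la H_P\ra_\phi-E_0$.

Each term of $P=\la v\ra_\phi-g\la A[0]\ra_\phi+\la P^f\ra_\phi$ is linear in $(I,I')$.
For the last one this is because $k$ has zero expectation in a real vector field. By the
Schwarz inequality the three terms are bounded by $C\delta^{1/2}$, $Cg\delta^{1/2}$ and
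$C\la H^f\ra_\phi^{1/2}\delta^{1/2}$. Minimizing over $\phi$ gives
$P^2\le C(1+g^2+E_P)(E_P-E_0)$.
\end{proof}

\begin{proposition}\label{P:bdd}
If $g\to g_\infty<\infty$, then {\rm(A1)--(A4)} can be satisfied with $\bar g=1$.
\end{proposition}

\begin{proof}
Take $P_*=w$, $T_k=0$, $V_t=1$, $\Gamma=v-w$ and $\beta_k=-gw\cdot U_k/\epsilon_k$. From
\begin{equation}\label{ak}
a_kK(P)=(K(P-k)+\epsilon_k)a_k+gU_k\cdot v
\end{equation}
we get $r_k=(gU_k-\beta_kk)\cdot\Gamma+\frac12\beta_kk^2$. Together with \eqref{crude}
this gives (A1)--(A3).

In this representation $K=\frac12\Gamma^2+\dG(\epsilon)+\text{const}$. Let $H^\infty_s$ be
the Fock Hamiltonian with coupling $g_\infty$ and $\sigma=0$. Since $gw\to0$, the
operator $\Gamma$ differs from the velocity operator of $H^\infty_s$ by $o(1)\Phi$. Either
$w\to0$ or $g_\infty=0$. In both cases $K(w)\ge0$ shows that the constant is at least
$-E_0^\infty-o(1)$. Hence, uniformly in $s$,
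\begin{equation}\label{cmpinf}
K(w+s)\ge\tfrac13(H^\infty_s-E_0^\infty)-o(1).
\end{equation}
Lemma \ref{L:mass} now gives the second inequality of (A4).

Suppose the first one fails with $\nu=\frac14$. Along a subsequence we then have
$\mu\to0$ and points $s$ with $e'_\mu(s)<\mu/4$, and $s\to0$ by \eqref{cmpinf}. For every
coupling, $H^\infty_0$ has at most one ground state up to a factor
\cite[Cor.~3.6]{Hi}. Choose unit vectors $\phi$ orthogonal to it in the spectral
subspaces $\{K_\mu<\mu/4\}$.

Since $T_k=0$, formula \eqref{pull} holds for all $k$, and Lemma \ref{L:soft} gives
$\|a^0_k\phi\|\le C|k|^{-1}1_{|k|\le\Lambda}$. So the expected photon number is bounded.
Away from $k=0$ the resolvents in \eqref{pull} are uniformly Lipschitz in $k$, and the
scalar coefficients of $r_k$ converge in $L^2(dk)$. By the Kolmogorov--Riesz theorem,
applied in each $n$-photon sector, the vectors $\phi$ have a norm limit point. By
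\eqref{cmpinf} it is a ground state of $H_0^\infty$. This contradicts their choice.
\end{proof}

\section{Strong coupling}

In this section $g\to\infty$. We put $\ve=g^{-1/2}$, so that $w=o(\ve)$.

\begin{proposition}\label{P:strong}
If $g\to\infty$, then {\rm(A1)--(A4)} can be satisfied with $\bar g=g$.
\end{proposition}

Let $\kappa=\frac12\|\curl u_1\|$, $u_i'=\curl u_i/2\kappa$ and
$u_{ij}=-\frac12(\partial_iu_j+\partial_ju_i)$. By parity and rotation symmetry, the six
fields $u_i,u_i'$ are orthonormal and orthogonal to the $u_{ij}$. Also $u_{ii}=0$. With
$B=A(u')$ and $S_{ij}=A(u_{ij})$,
\[
A[x]=A[0]+\kappa B\times x+Sx+\sj(A)(x)+O(|x|^3),\qquad
\sj(A)(x):=\tfrac12(x\cdot\nabla)^2A[0].
\]
Here $\sj(A)$ belongs to the space $\mathcal P$ of divergence-free homogeneous quadratic
vector fields.

We use two facts about an operator $\mathbb H$ that is the sum of $\dG(h)$ and finitely
many products of two linear fields without constant terms. Its symbol is the quadratic
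form obtained by replacing $a^0_k$ by $z_k$, $z\in\mathfrak h$.
\begin{itemize}
\item[(Q1)] If $h=\omega$ and the symbol is nonnegative, then $\mathbb H\ge-C$. To see this, choose
finitely many orthonormal $f_i$ so that all the linear fields are combinations of
$c_i=a^0(\omega^{1/2}f_i)$ and $c_i^*$. Use $H^0\ge\sum c_i^*c_i$. What remains is a sum of
squares plus a bounded constant.
\item[(Q2)] If the symbol is at least $\delta\|z\|^2$ with $\delta>0$, then $\mathbb H$ has a unique
ground state and a gap at least $\delta$. Indeed, by \cite[Thms.~1 and 2]{NNS} an
implementable Bogoliubov map $\mathcal U$ brings the symbol to the form
$\mathrm{diag}(\Xi,\bar\Xi)$, and $\mathbb H$ to $\dG(\Xi)+\text{const}$. Since
$\|\mathcal U^*(f\oplus0)\|\ge\|f\|$, we have $\Xi\ge\delta$.
\end{itemize}

\subsection{Moment bounds}

Let $W=1+H^0/g$. In the next lemma $\beta$ is arbitrary with $\int|k||\beta_k|^2\le g$, the
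$T_k$ are as in Section II, and $\mu\ge0$ is small.

\begin{lemma}\label{L:mom}
Fix $C_0$. Every monomial in $\ve v$, $B$, $\ve\Phi$, $g^{-1}P^f$ and $W$ is uniformly
bounded on the spectral subspace $\{K_\mu(P)\le C_0g\}$.
\end{lemma}

\begin{proof}
Let $\phi$ be a unit vector in this subspace. Since $K_\mu/g$ maps the subspace boundedly
into itself, a bound proved for all $\phi$ also holds for $K_\mu\phi/g$.

\emph{Powers of $W$.} Let $f=(W/(1+\delta W))^n$, viewed as a function of $H^0$. For
$|k|\le\Lambda$ the ratio $f(H^0+|k|)/f(H^0)$ and its inverse are $1+O(|k|/(H^0+g))$,
uniformly in $\delta>0$. The pull-through formula gives
$\|f\Phi f^{-1}-\Phi\|\le C_n\ve$, and hence $\|fvf^{-1}-v\|\le C_ng^{1/2}$. The operator
$N_\mu$ is $\dG(1_{|k|\le4\mu})$ plus finitely many products of linear fields. So
\eqref{crude} yields
\[
g\|W^{1/2}f\phi\|^2\le C_n\big(g\|f\phi\|^2+\|f\phi\|\,\|fK_\mu\phi\|\big).
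\]
Let $\delta\to0$ and use induction on $n\in\frac12\mathbb N$.

\emph{Powers of $B$.} Let $f=\la B_3\ra^n$, where $\la t\ra=(1+t^2)^{1/2}$, and suppose
$\|f\phi\|\le C$. The commutator $[\ve v,f]$ is $f'(B_3)$ times a field $\ve A(\cdot)$. It
is bounded on $\phi$ by H\"older's inequality and the first step. The IMS formula then
gives $\|\ve vf\phi\|\le C$. Now $i[\ve v_1,\ve v_2]=2\kappa B_3$. Take the matrix element
of this identity between $B_3\la B_3\ra^{-1}f\phi$ and $f\phi$ to get
$\|\la B_3\ra^{n+1/2}\phi\|\le C$. The other components are the same.

\emph{General monomials.} By \eqref{comm}, commutators of the generators are bounded
combinations of $1$, $B$ and $\ve\Phi$. Monomials without $\ve v$ are therefore bounded,
by reordering and the Schwarz inequality. Suppose all monomials with at most $r$ factors
$\ve v$ are bounded, and let $M$ be one. Then
\[
\|\ve vM\phi\|^2\le C+C|\la M\phi,[K_\mu/g,M]\phi\ra|\le C+C\|\ve vM\phi\|,
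\]
because $[K_\mu/g,M]=\ve v\cdot M'+M''$, where $M',M''$ contain at most $r$ such factors.
Induction on $r$ completes the proof.
\end{proof}

\subsection{The fast system and the classical field}

For $B\in\RR^3$, $b\in\mathcal P$ and $\sa(\xi)=\kappa B\times\xi+b(\xi)$, define
\[
\mathsf h(B,b)=\tfrac12(p_\xi+\sa)^2+\tfrac12\xi^2\ \text{ on }L^2(\RR^3_\xi),\qquad
K_F(b)=g\,\mathsf h(B,b)+\tfrac12p_B^2\ \text{ on }L^2(\RR^3_\xi\times\RR^3_B).
\]
Their ground state energies are $\lambda(B,b)$ and $E_F(b)$. Let $\chi_0$ be the Gaussian
ground state of $\mathsf h(0,0)$. Let $\chi^g$ be the product of $\chi_0$ and the ground
state of $\frac12p_B^2+\frac12g\kappa^2B^2$. Put
\[
\gamma(\sa)=\min_G\int|\sa-\nabla G|^2\chi_0^2\,d\xi .
\]
The minimizer $G_\sa$ solves an Ornstein--Uhlenbeck equation. It is a polynomial in $\xi$
and is linear in $\sa$. The field $\tilde\sa=\sa-\nabla G_\sa$ satisfies
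$(p_\xi\circ\tilde\sa)\chi_0=0$.

For $|b|\le1$, the three steps of Lemma \ref{L:mom} apply to $K_F(b)$, with $W=1+\xi^2$,
with truncated weights, and with $(p_\xi+\sa,\ve p_B)$ in the role of $\ve v$. Thus all
monomials in $\xi,p_\xi,B,\ve p_B$ are uniformly bounded on $\{K_F(b)\le C_0g\}$. The
analogous bounds hold for $\mathsf h$ when $\sa$ is bounded.

\begin{lemma}\label{L:fast}
{\rm(a)} $\lambda(B,b)\ge\frac32+c\min(1,\|\curl\sa\|^2)$, for any norm on affine vector
fields. Also $E_F(b)\ge E_F(0)$.

\noindent{\rm(b)} As $g\to\infty$ and $b\to0$, the operator $K_F(b)$ has a simple ground
state $\chi_b=\chi^g+o(1)$ and a gap at least $cg^{1/2}$. The function $E_F$ is $C^{1,1}$
near $0$, with Hessian $g(\gamma+o(1))$.
\end{lemma}

\begin{proof}
(a) Write the normalized ground state of $\mathsf h$ as $\chi_0f$, and let
$\mathsf d=(p_\xi+\sa)f$. Then $\delta^2:=2\lambda-3=\int|\mathsf d|^2\chi_0^2$. The
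diamagnetic inequality and the gap of the oscillator give
$\|(|f|-1)\chi_0\|\le C\delta$. Moreover
$\curl\operatorname{Re}(\bar f\mathsf d)=|f|^2\curl\sa+O(|\mathsf d|^2)$. Integrate this
against $\varphi\curl\sa/\|\curl\sa\|$, where $\varphi\ge0$ is a fixed test function. For
small $\delta$ we get $\|\curl\sa\|\le C\delta$.

In the representation where $\xi$ and $p_B$ are diagonal, $p_\xi+\kappa B\times\xi$ is
$-i$ times a real vector field. So $E_F(b)\ge E_F(0)$ is again the diamagnetic
inequality.

(b) The perturbation $b$ is not relatively bounded, so we use the following remark. Let
$h_t=h+th'+t^2h''$ be differential operators with polynomial coefficients. Suppose they
have a uniform gap, and ground states $\chi_t$ that are bounded in Schwartz space. Let $Q$
project off the ground state of $h$. Then
\[
Q\chi_t=-(h-E_0)^{-1}Q(th'+t^2h''-E_t+E_0)\chi_t .
\]
Hence, with a suitable phase, $\chi_t$ is Lipschitz in $L^2$ and continuous in Schwartz
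space, and $E_t$ is given by second order perturbation theory up to $o(t^2)$.

\emph{Harmonic approximation.} By compactness, $\mathsf h$ has a uniform gap for small
$\sa$. By the remark, $\lambda$ is $C^2$ there, with Hessian $\gamma$ at $0$. It is even in
$B$, by reflection of $\xi$ combined with complex conjugation. Together with (a), this
shows for small $b$ that $\lambda(B,b)-\lambda(0,b)\ge c\min(1,B^2)$. This difference
equals $(\frac12\kappa^2+o(1))B^2$ as $(B,b)\to0$.

Now $K_F(b)\ge g\lambda(B,b)+\frac12p_B^2$. For small $B$, the excited states of
$\mathsf h$ cost an additional $cg$. For an upper bound, use the ground state of
$\mathsf h(B,b)$ times a truncated Gaussian of width $g^{-1/4}$ in $B$. Rescaling $B$ by
$g^{1/4}$, we obtain the gap, the form of $\chi_b$, and
\begin{equation}\label{EF}
E_F(b)=g\lambda(0,b)+\tfrac32\kappa g^{1/2}+o(g^{1/2}).
\end{equation}

\emph{The Hessian.} Fix a direction $b'\in\mathcal P$, and let
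$M=(p_\xi+\sa)\circ\tilde b'$. By a gauge transformation, $K_F(b+tb')$ is equivalent to
$K_F(b)+gtM+\frac12gt^2|\tilde b'|^2$. Let $\Delta=K_F(b)-E_F(b)$, and let $Q$ project off
$\chi_b$. By the remark, the second derivative in the sense of Taylor expansion is
\[
g\la|\tilde b'|^2\ra_{\chi_b}-2g^2\|\Delta^{-1/2}QM\chi_b\|^2 .
\]
The first term is $g(\gamma(b')+o(1))$. We show that the second is $o(g)$. For the
spectral region $\Delta>g$ this follows from $M\chi_b\to0$. For the region $\Delta\le g$,
we must show $\la\psi,M\chi_b\ra=o(g^{-1/4})$ for all $\psi=Q\psi$ in that region with
$\la\Delta\ra_\psi=g^{1/2}$.

Such $\psi$ are bounded, by the gap. For $|z|\le1$ the vector $\psi_z=\chi_b+z\psi$ has
bounded moments, and its $\xi$-dependence is asymptotically $\chi_0$. So
$\la|\tilde b'|^2\ra_{\psi_z}=\gamma(b')\|\psi_z\|^2+o(1)$. Let $\lambda'$ be the
derivative of $\lambda(0,b)$ in the direction $b'$. Test the gauge-transformed inequality
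$K_F(b+tb')\ge E_F(b+tb')$ with $\psi_z$, for $t=\pm g^{-1/4}$. By \eqref{EF},
\[
g^{1/4}|\la M-\lambda'\ra_{\psi_z}|\le|z|^2+o(1).
\]
Polarization gives $g^{1/4}|\la\psi,M\chi_b\ra|\le C|z|+o(1)/|z|$, and $|z|$ is
arbitrarily small. Finally, by Schwarz's theorem on second symmetric derivatives, a
continuous function with bounded second Taylor coefficients along all lines is
$C^{1,1}$.
\end{proof}

Choose a smooth cutoff $0\le\vartheta\le1$ on $\mathcal P$, of small support and equal to
$1$ near $0$. Put $\cV=E_F(0)+\vartheta\,(E_F-E_F(0))$. Then
\[
\cV(0)\le\cV\le E_F,\qquad|\nabla^2\cV|\le Cg,\qquad\hat K(b):=K_F(b)-\cV(b)\ge0 .
\]
Let $A_*$ minimize
\[
\tfrac12\la A,(\omega^2-(w\cdot k)^2)A\ra+gw\cdot A[0]+\cV(\ve\sj(A))
\]
among fields with $\|\omega A\|<\infty$. It is even. Comparison with $A=0$ gives
$\|\omega A_*\|\le Cg|w|=o(g^{1/2})$, so $b_*:=\ve\sj(A_*)\to0$. Define $J_*$ by
$A(J_*)=gw\cdot A[0]+\ve\nabla\cV(b_*)\cdot\sj(A)$. Then
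$(\omega^2-(w\cdot k)^2)A_*=-J_*$. We choose
\[
\epsilon_k\beta_k=-[a_k,A(J_*)]=:-gw\cdot U_k-m_k,\qquad P_*=-gA_*[0].
\]
The mean fields of this representation are $A_*$ and $\Pi_*=-w\cdot\nabla A_*=o(1)$.
Moreover
\begin{equation}\label{shift}
|\beta_k|=o(g^{1/2})|k|^{-3/2},\qquad H^f-w\cdot P^f+A(J_*)=\dG(\epsilon)+\text{const}.
\end{equation}
The function $\cV_2(b)=\cV(b)-\cV(b_*)-\nabla\cV(b_*)\cdot(b-b_*)$ satisfies
\begin{equation}\label{V2}
\cV_2(b)\ge\tfrac g2\gamma(b-b_*)\,1_{|b-b_*|\le g^{-1/4}}-o(g)|b-b_*|^2 .
\end{equation}
For $|b|\le|b_*|^{1/2}+g^{-1/8}$ this follows from Lemma \ref{L:fast}(b). For larger
$|b|$, use $\cV\ge\cV(0)$, which gives $\cV_2\ge-Cg|b_*||b|$.

\subsection{Separation of fast and slow variables}

We restore the electron position $x$ and its momentum $p$, and add a dummy oscillator
with Hilbert space $L^2(\RR^3)$. The original field operators in this laboratory frame
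carry a tilde. Thus $v=p+g\tilde A[x]$, the total momentum is $\bP=p+\tilde P^f$, and
\[
\bK=\tfrac12v^2+\tilde H^f-w\cdot\bP+L(w)\ \cong\int^\oplus K(P)\,dP\ \ge0 .
\]
We introduce new canonical variables $(\xi,p_\xi)$, $(B,p_B)$ and $(A,\Pi)$. Put
$q=A(u)$, $\pi=\Pi(u)$, $q'=A(u')$, $\pi'=\Pi(u')$ and $\zeta=\xi+\ve\pi$. The pair
$(q',\pi')$ is the dummy oscillator, and
\begin{equation}\label{canon}
\begin{aligned}
x&=\ve\zeta,&\tilde A&=A+\Delta_A,&\Delta_A&=\ve p_\xi\cdot u+(B-q')\cdot u',\\
p&=-g(q+Sx),\quad&\tilde\Pi&=\Pi+\Delta_\Pi,\quad&
\Delta_\Pi&=-g^{1/2}\zeta\cdot u+(p_B-\pi')\cdot u'-\tfrac12\zeta_i\zeta_ju_{ij}.
\end{aligned}
\end{equation}
This change of variables is unitary. It consists of the gauge transformation
$\exp(-\frac i2g\,x\cdot Sx)$, a linear symplectic map of $(x,p,q,\pi)$, and the exchange
of the modes $u'$ with the dummy oscillator. The Hilbert space becomes
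$L^2(\RR^3_\xi\times\RR^3_B)\otimes\cF$.

Given $\bar q\in\RR^3$, let $\fB$ be the set of polynomials of bounded degree, with
bounded coefficients, in
\[
\xi,\ p_\xi,\ B,\ \ve p_B,\ q-\bar q,\ \pi,\ q',\ \pi',\ \ve\Phi,\ W .
\]
Let $\fB_0$ consist of those in which every term has a factor $B$, $\ve p_B$ or
$\ve\Phi$, or a coefficient tending to $0$. A sequence of unit vectors $\Psi$ is
\emph{tempered} if, for some choice of $\bar q$, all $\|M\Psi\|$ with $M\in\fB$ are
bounded.

We next construct tempered vectors from vectors in a fiber. In the fiber put
\[
Y=-g^{-1}\Pi[0]-g^{-2}(\Pi[0]\cdot\nabla)\Pi[0].
\]
This is the position of the electron relative to the center of its cloud. Since
$\nabla u_i[0]=0$, \eqref{comm} gives
\begin{equation}\label{Y}
\sD_jY_i=\delta_{ij}+g^{-2}\textstyle\sum\Phi\Phi',\qquad
[a_k,Y]=g^{-1}|k|^{1/2}1_{|k|\le\Lambda}\,(O(1)+g^{-1}\Phi).
\end{equation}
Fix $R\ge1$, and let $F$ be the $L^2$-normalized multiple of $\exp(-g^2x^2/2R^2)$. The map
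\[
(\cJ\phi)(x)=e^{i(P-P^f)\cdot x}F(x-Y)\phi\otimes\chi_0
\]
is an isometry from the fiber $P$ to the laboratory space. Here $\chi_0$ is the state of
the dummy oscillator. We call a field in the fiber \emph{slow} if it has the form
\[
Z=A^0(f)+\Pi(f')+\ve\Pi(f'')+z,\qquad f'\perp u_i,u_i',
\]
where $A^0(f)$, $\Pi(f')$, $\Pi(f'')$ and $z$ are linear fields.

\begin{lemma}\label{L:loc}
Let $\phi$ be a unit vector as in Lemma \ref{L:mom}. Then $\Psi=\cJ\phi$ is tempered, with
$\bar q=-P/g$. With $C$ independent of $R$,
\begin{gather}
\la\bK\ra_\Psi\le\la K(P)\ra_\phi+CR^{-2},\qquad\|(\bP-P)\Psi\|\le Cg/R,\label{IMS}\\
\big(R(\bP-P)/g-i\pi/R\big)\Psi\to0.\label{constr}
\end{gather}
For slow $Z$ we have $\|Z\phi\|\le C_R\|(H^0+1)^{1/2}\Psi\|$.
\end{lemma}

\begin{proof}
After removal of the factor $e^{i(P-P^f)\cdot x}$, the velocity is $v-i\nabla_x$ and
$\bP-P=-i\nabla_x$. Commute these operators and $a_k$ through $F(x-Y)$, and use
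$\int F\nabla F=0$. The excess energy is
\[
\frac{g^2}{2R^2}\Big(\frac12\sum_{i,j}\|(\delta_{ij}-\sD_jY_i)\phi\|^2
+\int|k|\,\|[a_k,Y]\phi\|^2\Big).
\]
This is $O(R^{-2})$ by \eqref{Y} and Lemma \ref{L:mom}. With $X=x-Y$ we have
$R(\bP-P)\Psi/g=igX\Psi/R$, and $gX/R$ has a fixed Gaussian distribution. This proves
\eqref{IMS}.

The same commutations bound all monomials in $gX$, $(\bP-P)/g$ and the generators of
Lemma \ref{L:mom}, with the fields centered at $x$. In particular $\zeta=g^{1/2}x$ has
bounded moments. By Taylor's formula, recentering a field at the origin changes it by
$\zeta$ times an $x$-dependent field $\ve\Phi+O(1)$. The latter is controlled by $W$,
uniformly in $x$. One more order of Taylor's formula, and the definition of $Y$, give
\[
\pi=gx+\tilde\Pi[0]=gX+gY+\tilde\Pi[x]-(Y\cdot\nabla)\tilde\Pi[x]+O(\ve)=gX+O(\ve)
\]
in all moments. This proves \eqref{constr}. The remaining generators of $\fB$ are
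controlled by
\begin{gather*}
\xi=-\ve\tilde\Pi[0],\qquad B=\tilde A(u'),\qquad p_B=\tilde\Pi(u'),\\
p_\xi=\ve v-g^{1/2}(\tilde A[x]-\tilde A[0]-Sx),
\end{gather*}
and by
\begin{equation}\label{qP}
q-\bar q=-(\bP-P)/g-Sx+\tilde P^f/g .
\end{equation}
Finally, let $Z$ be slow. Commute it through $F$, recenter it, and insert \eqref{canon}.
The large terms of $\Delta_\Pi$ drop out because $f'\perp u,u'$. What remains is a linear
field in the new variables, plus terms that are bounded on $\Psi$.
\end{proof}

Write $\cF=L^2(\RR^6)\otimes\cF'$, where the first factor carries the modes $u,u'$. Let
$A',\Pi'$ be the components of $A^0,\Pi^0$ orthogonal to these modes, and let
$q^0=A^0(u)$. For $t\in\RR^3$, let $H'(t)$ be $H^0$ plus the symmetrically ordered finite
rank correction for which the symbol is
\[
\tfrac12\|\Pi'\|^2+\tfrac12\|\omega(A'+t\cdot u)\|^2+\tfrac12\gamma(\sj(A'+t\cdot u)).
\]
This operator acts on $\cF'$ only. Let $\mathsf e=\inf\operatorname{spec}H'(0)$, and let
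$H_6$ be the harmonic oscillator on $L^2(\RR^6)$. By (Q1), $H'(0)+H_6\ge cH^0-C$. We claim
that
\begin{equation}\label{Hq}
H'(t)-\mathsf e\ge c\,(H'(0)-\mathsf e+t^2).
\end{equation}
Complete the square in $A'$, approximating the required shift in the norm
$\|\omega\cdot\|$ by unitary shifts. This gives $H'(t)\ge\mathsf e+ct^2$, because a field
with $A[0]=t$ has $\|\omega A\|\ge c|t|$. Combine this with
$H'(0)+H'(2t)=2H'(t)+O(t^2)$ to get \eqref{Hq}.

The next lemma is the main estimate. In it $b=\ve\sj(A)=b_*+\ve\sj(A^0)$ is an operator,
and $\hat K=\hat K(b)$.

\begin{lemma}\label{L:BO}
Let $\Psi$ be tempered.

\noindent{\rm(a)} $\la\hat K+H^0\ra_\Psi\le C(\la\bK\ra_\Psi+1)$.

\noindent{\rm(b)} Suppose $\la\bK\ra_\Psi$ is bounded. Then the distance of $\Psi$ from
$\chi^g\otimes\cF$ tends to $0$, and $M\Psi\to0$ for $M\in\fB_0$. Put
$\Psi'=\vartheta(g^{-1/4}\sj(A^0))\Psi$. Then $\Psi'-\Psi\to0$, and with $c$ independent of
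$\Psi$,
\[
c\,\la H'(0)-\mathsf e+|q^0|^2\ra_{\Psi'}\le\la\bK\ra_\Psi+o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: expansion.} We write $\simeq$ for equality up to terms $M$ and $M\Phi$ with
$M\in\fB_0$. Products are symmetrized. By \eqref{canon},
$v=g^{1/2}p_\xi+g(\tilde A[x]-\tilde A[0]-Sx)$. Expand to fourth order in $x$. The Taylor
remainder is $O(\ve^2)$ on $\Psi$ and changes $\la\bK\ra_\Psi$ by $O(\ve)$, so we omit
it. Since $A_*$ is even, we find $v=v_F+z_1+\ve z_2$, where
\begin{align*}
v_F&=g^{1/2}(p_\xi+\kappa B\times\xi+b(\xi)),\qquad
z_1=\kappa B\times\pi+(\pi\cdot\nabla)b_*(\xi)\in\fB_0,\\
z_2&\simeq z_3:=\sj(p_\xi\cdot u)(\xi)+(\pi\cdot\nabla)\sj(A^0)(\xi)
+\tfrac16(\xi\cdot\nabla)^3(A^0-q'\cdot u')[0].
\end{align*}
Next insert \eqref{canon} into the quadratic operators $\tilde H^f$ and $\tilde P^f$. Using
$w=o(\ve)$, $\|\omega A_*\|=o(g^{1/2})$ and parity, we get
\begin{align*}
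\tilde H^f&\simeq H^f+\tfrac g2\xi^2+\tfrac12p_B^2+\cR_0
-\tfrac12\xi_i\xi_j\Pi(u_{ij})+\tfrac18\|\xi_i\xi_ju_{ij}\|^2,\\
\cR_0&:=-\tfrac12\Pi^0(u)^2-\tfrac12\Pi^0(u')^2-q'\cdot A^0(\omega^2u')
+\tfrac12\|\omega\,q'\cdot u'\|^2,\\
-w\cdot\bP&\simeq-w\cdot P^f+gw\cdot q+n\cdot p_B,\qquad
n_i:=\la u_i',w\cdot\nabla A_*\ra\to0 .
\end{align*}
By \eqref{shift} there is a number $\cE_*$ such that
\begin{equation}\label{exp}
\bK\simeq\cE_*+\hat K+\cV_2(b)+\dG(\epsilon)+\cR_0+\cR_1+\mathcal X,
\end{equation}
where
\[
\cR_1=p_\xi\circ z_3-\tfrac12\xi_i\xi_j\Pi(u_{ij})+\tfrac18\|\xi_i\xi_ju_{ij}\|^2,\qquad
\mathcal X=v_F\circ z_1+n\cdot p_B .
\]
Note that $H^0+\cR_0+\frac12\gamma(\sj(A^0))=H'(q^0)$.

\emph{Step 2: the term $\mathcal X$.} The operator $b'=b-\ve\sj((q-\bar q)\cdot u)$ commutes
with $\pi$. Since $K_F$ is quadratic in $b$ and $|\nabla^2\cV|\le Cg$,
\[
\hat K(b')\le\hat K(b')+\hat K(2b-b')\le2\hat K+M\quad\text{for some }M\in\fB .
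\]
For fixed $\pi$, write $(\pi\cdot\nabla)b_*(\xi)=\kappa B_0\times\xi+S_0\xi$ with $S_0$
symmetric. Translate $B$ by $t\ve B_0$. Then conjugate with the phase
\[
\exp it\big(\ve\kappa\,\xi\cdot(B\times\pi)+\tfrac\ve2\,\xi\cdot S_0\xi+n\cdot B\big).
\]
In $K_F(b')$ this adds $tz_1$ to the velocity and $t(n+\ve\kappa\,\pi\times\xi)$ to $p_B$.
The transformed $\hat K(b')$ is still nonnegative. Hence, for $t\ge1$,
\begin{equation}\label{X}
|\la\mathcal X\ra_\Psi|\le t^{-1}(2\la\hat K\ra_\Psi+C)+t\sum_{M_0}|\la M_0\ra_\Psi|,
\end{equation}
where the sum runs over finitely many $M_0\in\fB_0$ that do not depend on $t$.

The terms $\cR_0$, $\cR_1$ and those omitted in \eqref{exp} have expectations
$O(1+\la H^0\ra_\Psi^{1/2})$. By \eqref{V2}, $\cV_2\ge-o(1)(H^0+1)$. Taking $t=4$, we get
\begin{equation}\label{coer}
\la\bK\ra_\Psi\ge\cE_*+\tfrac12\la\hat K+H^0\ra_\Psi-C .
\end{equation}

\emph{Step 3: bounded energy.} Suppose $\la\hat K+H^0\ra_\Psi\le C$. Then $\Psi$ is
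concentrated where $|b-b_*|\le g^{-1/4}$. By Lemma \ref{L:fast}(b), its distance from
$\chi^g\otimes\cF$ tends to $0$. Since all moments are bounded, $B\Psi$, $\ve p_B\Psi$ and
$\ve\Phi\Psi$ tend to $0$. Hence $M\Psi\to0$ for all $M\in\fB_0$, and
$\la\mathcal X\ra_\Psi\to0$ by \eqref{X}.

For the same reason we may replace each polynomial in $(\xi,p_\xi)$ in $\cR_1$ by its mean
in $\chi_0$. The mean of $p_\xi\circ f(\xi)$ vanishes, and $u_{ii}=0$. So
$\la\cR_1\ra_\Psi$ tends to a constant $c_0$ that does not depend on $\Psi$. Thus
\begin{equation}\label{lim}
\la\bK\ra_\Psi=\cE_*+c_0+\la\hat K+\cV_2+H^0+\cR_0\ra_\Psi+o(1).
\end{equation}

\emph{Step 4: the constant.} For a fixed unit vector $\varphi\in\cD$ take
\[
\Psi=\exp\big(-i\ve G_{\sj(A^0)}(\xi)\big)\,\chi_{b_*}\otimes\varphi .
\]
This vector is tempered. The phase replaces $b-b_*$ by the field
$\ve(\sj(A^0)-\nabla G_{\sj(A^0)})$. By the Feynman--Hellmann formula, the linear term of
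$K_F$ then cancels that of $\cV$, and
$\la\hat K+\cV_2\ra_\Psi=\frac12\la\gamma(\sj(A^0))\ra_\varphi+o(1)$. So \eqref{lim}
applies, and $\bK\ge0$ gives $\cE_*+c_0+\la H'(q^0)\ra_\varphi\ge-o(1)$.

The infimum of $\la H'(q^0)\ra_\varphi$ over $\varphi$ is $\mathsf e$. The operators $H'$
depend on the member of the sequence only through $\sigma$, and they converge as forms
relative to $H^0+1$. Therefore
\begin{equation}\label{const}
\cE_*+c_0+\mathsf e\ge-o(1).
\end{equation}

Part (a) follows from \eqref{coer} and \eqref{const}. For (b), Step 3 applies by (a). The
operator $H^0+\cR_0$ is bounded below by (Q1). The IMS formula in the variable $\sj(A^0)$
and \eqref{V2} therefore give
$\la\cV_2+H^0+\cR_0\ra_\Psi\ge\la H'(q^0)\ra_{\Psi'}-o(1)$. Now use \eqref{lim},
\eqref{const} and \eqref{Hq}.
\end{proof}

\subsection{Verification of (A1)--(A3)}

We return to the fiber. Split $\phi=\phi_<+\phi_>$ according to whether $K(P)\le g$ or
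$K(P)>g$. Apply Lemmas \ref{L:loc} and \ref{L:BO}(a) to $\phi_<$, with $\mu=0$ and $R=1$.
Apply \eqref{crude} to $\phi_>$. We obtain
\begin{equation}\label{slow}
\|Z\phi\|\le C\|\phi\|_1\qquad\text{for all slow }Z .
\end{equation}
Since $s=(v+P^f)/g-A^0[0]$, this and \eqref{crude} prove (A1).

Every divergence-free polynomial field is the curl of a polynomial field. So there is a
linear map $\mathsf T$, from such fields of degree at most $3$ to divergence-free fields
with Fourier support in the shell, such that $(\mathsf Tf)[x]=f(x)+O(|x|^4)$. We apply it
to smooth fields through their Taylor polynomials. Let $h_i=\mathsf T\mathbf e_i$ and
$V_t=e^{it\cdot\Pi(h)}$. Then (A2) holds with
\[
\Gamma_i=-v_j\circ\Pi(\partial_jh_i)-A(\omega^2h_i)-gw_i,\qquad
D(t)=\tfrac12\sum_j\Pi(t\cdot\partial_jh)^2+\tfrac12\|\omega\,t\cdot h\|^2,
\]
because $\Pi(\partial_jh_i)$ is slow.

\begin{lemma}\label{L:good}
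The following operators $X$ satisfy $\pm X\le C(K+1)$.

\noindent{\rm(a)} $X=v_j\circ Z_j$, where the $Z_j$ are slow and symmetric, and
$\sD_iZ_j-g^{1/2}c_{ij}$ is slow for some bounded symmetric matrix $(c_{ij})$.

\noindent{\rm(b)} $X=\Pi(f)$, where $f$ is real, $\|f\|\le C$, and $f$ has Fourier support in
the shell.
\end{lemma}

\begin{proof}
Let $y=-\Pi(h)/g$, so that $\sD_iy_j=\delta_{ij}+g^{-1}\Pi(\partial_ih_j)$.

(a) By \eqref{crude} and \eqref{slow},
\[
|\la\phi'_>,X\phi\ra|\le\|v\phi'_>\|\,\|Z\phi\|+\|\sD_jZ_j\,\phi'_>\|\,\|\phi\|
\le C\|\phi'\|_1\|\phi\|_1 .
\]
It remains to treat $\phi=\phi_<$. The fields $Z'_j=Z_j-\frac12g^{1/2}c_{jl}y_l$ are slow.
Put $G=y_j\circ Z_j'$. Because $c$ is symmetric, $\sD_iG-Z_i$ is a sum of terms
$g^{-1}\Phi\circ Z''$ with $Z''$ slow. Also $i[H^f,G]$ is a quadratic polynomial in fields
$\ve\Phi$ with bounded coefficients. So Lemma \ref{L:mom} gives
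$|\la X-i[K,G]\ra_\phi|\le C\|\phi\|_1^2$. The same lemma gives
$\|yK\phi\|\le C\ve\|K\phi\|\le C\|\phi\|_1$. Hence
$|\la i[K,G]\ra_\phi|\le2\|yK\phi\|\,\|Z'\phi\|\le C\|\phi\|_1^2$.

(b) Let $G=A(f)+A_*(\partial_lf)\,y_l$. The fields
\[
Z_j=\sD_jG=-A^0(\partial_jf)+g^{-1}A_*(\partial_lf)\,\Pi(\partial_jh_l)
\]
satisfy the hypotheses of (a), with $g^{1/2}c_{ij}=A_*(\partial_i\partial_jf)$.
Conjugation with $e^{\pm iG}$ changes $v$ by $\pm Z+O(\ve)$. It changes $H^f$ by
$\pm\Pi(f)+\ve\Phi+O(1)$. The conjugated operator $K$ is nonnegative. Hence
$\pm(v\circ Z+\Pi(f))\le C(K+1)$, and (b) follows from (a).
\end{proof}

We now choose
\[
T_k=T_k^\perp+g^{-1}\beta_k\,k\cdot h,\qquad T^\perp_k=-\mathsf T(U_ke^{-ik\cdot x}).
\]
By \eqref{ak} and \eqref{comm}, the constant coefficient of $v$ in $r_k$ is
$gU_k+gT_k[0]-\beta_kk=0$. The remaining terms are
\[
r_k=v_j\circ\Pi((\partial_j+ik_j)T_k)-\Pi\big(\tfrac12k_j(\partial_j+ik_j)T_k+i|k|T_k\big)
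+A(\omega^2T_k)+|k|\beta_k .
\]
Put $c_k=-T_k[0]$ and $T_k'=T_k^\perp+U_k\cdot h$, so that $\|T_k'\|\le C|k|^{1/2}$. Then
\begin{align*}
r_k'={}&v_j\circ\Pi(\partial_jT'_k+ik_jT^\perp_k)+ig^{-1}\beta_k\,k_jk_l\,v_j\circ\Pi(h_l)\\
&-\Pi\big(\tfrac12k_j(\partial_j+ik_j)T_k+i|k|T_k\big)+A^0(\omega^2T'_k)
+\big(A_*(\omega^2T_k')-m_k\big).
\end{align*}
We divide by $|k|^{1/2}$ and bound the five terms in turn.
\begin{itemize}
\item The test function in the first term is $O(|x|^3)$ at the origin, so Lemma
\ref{L:good}(a) applies with $c_{ij}=0$.
\item By \eqref{shift}, the same lemma applies to the second term, with $c_{ij}$
proportional to $k_ik_j$.
\item The third term is covered by Lemma \ref{L:good}(b), and the fourth by \eqref{slow}.
\item Since $T_k'[0]=0$, we have $\la J_*,T_k'\ra=-m_k$. By the equation for $A_*$, the last
term is $O(w^2\|\omega A_*\|\,\|T'_k\|)=o(|k|^{1/2})$.
\end{itemize}
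This proves (A3).

\subsection{Verification of (A4)}

Fix a small $\mu>0$ and take $R=\mu^{-2}$. The constants below do not depend on $\mu$.
Let $s$ be any sequence of points. Let $\phi$ be a unit vector in $\{K_\mu(P)\le1\}$, if
there is one, and let $\Psi=\cJ\phi$. Lemma \ref{L:BO}(b) applies.

Since $\la H^0\ra_\Psi$ and all moments of $W$ are bounded, $\|H^0\Psi\|=o(g)$. By
\eqref{canon}, $(\tilde P^f-\dG(k))/g\in\fB_0$. Now $q-\bar q=q^0+s$, so
\eqref{IMS}--\eqref{qP} yield
\begin{equation}\label{zero}
\|(q^0+s)\Psi\|\le C/R+o(1),\qquad\big(R(q^0+s)+i\pi/R\big)\Psi\to0 .
\end{equation}
With Lemma \ref{L:BO}(b) we get $cs^2\le\la K\ra_\phi+CR^{-2}+o(1)$. This is the second
inequality of (A4).

Let $a_k'$ be $a^0_k$ with $A^0,\Pi^0$ replaced by $A',\Pi'$, and let
$N'=\int_{|k|\le4\mu}a_k'^*a_k'$. By the choice of $T_k^\perp$, the field
$|k|^{1/2}(d_k-a_k')$ in the fiber is slow. Hence
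$\la N'\ra_\phi\le2\la N_\mu\ra_\phi+C\mu^2$.

In passing from $\phi$ to $\Psi'$, the operator $a'_k$ acquires a phase $e^{ik\cdot x}$.
It also changes by $|k|^{-1/2}$ times terms controlled by $\zeta$, $\zeta^2$ and
$\zeta\,\ve\Phi$, and by commutators with the two cutoffs, which tend to $0$. Here we used
\eqref{shift} to bound $\beta_k(e^{ik\cdot x}-1)$. Since $\zeta=g^{1/2}Y+o(1)$ on $\Psi$,
these terms are eventually bounded independently of $R$. So
$\la N'\ra_{\Psi'}\le C\la N_\mu\ra_\phi+C\mu^2$. If $\phi$ lies in
$\{K_\mu(P)\le\nu\mu\}$, we conclude that
\begin{equation}\label{last}
\la H'(0)+\mu N'-\mathsf e\ra_{\Psi'}\le C(\nu\mu+\mu^3)+o(1).
\end{equation}

The symbol of $H'(0)+H_6$ is at least $c\|\omega^{1/2}z\|^2$. The symbol of $a_k'-a_k^0$ is
bounded by $C|k|^{-1/2}\|\omega^{1/2}z\|$. So the symbol of $H'(0)+\mu N'+H_6$ is at least
$c\mu\|z\|^2$. By (Q2), $H'(0)+\mu N'$ has a unique ground state on $\cF'$, with gap at
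least $c\mu$. Its energy is at least $\mathsf e$.

For small $\nu$ and $\mu$, \eqref{last} shows that $\Psi$ is eventually within distance
$\frac12$ of the vectors whose factor in $\cF'$ is this ground state. The other factors
of $\Psi$ are determined up to $o(1)$. They are $\chi^g$ in $(\xi,B)$, the state $\chi_0$ in
$q'$, and the Gaussian in $q$ given by \eqref{zero}. Thus $\cJ\phi$ is not orthogonal to a
certain vector that does not depend on $\phi$. As $\cJ$ is linear, the subspace
$\{K_\mu(P)\le\nu\mu\}$ has dimension at most one. This proves (A4) and Proposition
\ref{P:strong}. \qed

\section{The second derivative of the ground state energy}

\subsection{Proof of Theorem \ref{T1} and Corollary \ref{C1}}

We claim that there is $C_*$, depending only on $\Lambda$, with the following property.
Whenever $\sigma\le C_*^{-1}$, $|w|\le\frac12$ and $g|w|^2\le C_*^{-1}$, the conclusion of
Proposition \ref{P:IR} holds with $\bar g=1+g$, $C=C_*$ and $c=C_*^{-1}$. Otherwise,
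counterexamples for $C_*=1,2,\dots$ would form a sequence obeying \eqref{seq}. On a
subsequence $g$ converges in $[0,\infty]$. Propositions \ref{P:IR}, \ref{P:bdd} and
\ref{P:strong} then give a contradiction.

Compare the Taylor polynomials \eqref{taylor} at two nearby points. This shows that $L$ is
$C^2$ on the ball $|w|<\min(\frac12,(C_*g)^{-1/2})$, that $\nabla^2L$ is comparable to
$(1+g)^2$, and that $\nabla^2L$ has Lipschitz constant $O((1+g)^3)$.

The supremum defining $L(w)$ is attained, by \eqref{crude}. Since $L$ is differentiable,
it is attained at $P=\nabla L(w)$. As $L$ is radial, $\nabla L$ is a diffeomorphism onto a
ball of radius at least $c(1+g)^{3/2}$. On this ball $E^\sigma$ is therefore the Legendre
transform of $L$, and $\nabla^2E^\sigma_P=(\nabla^2L(w))^{-1}$. Since $(1+g)^2$ is
comparable to $1+\alpha$, we obtain the bounds of the theorem.

By relative form bounds, $E^\sigma\to E$ locally uniformly as $\sigma\to0$. In the same way
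$L(w)\to w^2/2$ as $\alpha\to0$, uniformly in $\sigma$ and $|w|\le\frac12$. The Hessians are
uniformly Lipschitz, so they converge as well. In particular, for small $\alpha$ the
image of $\nabla L$ contains a neighborhood of $\{|P|\le\frac13\}$. \qed

\subsection{Proof of Theorem \ref{T2}}

We use Section IV with $\sigma=0$ and $w=0$, so that $A_*=0$. Define
\begin{gather*}
\lambda_0(b)=\inf_B\lambda(B,b),\qquad
\mathcal Q(t,b)=\inf\{\tfrac12\|\omega A\|^2:\ A[0]=t,\ \sj(A)=b\},\\
\cE(\mathsf p)=\inf_b\,\big(\mathcal Q(-\mathsf p,b)+\lambda_0(b)\big).
\end{gather*}
Here $\mathcal Q$ is a positive definite quadratic form, and $\cE$ is continuous.

\begin{lemma}\label{L:Gamma}
If $\mathsf p_g\to\mathsf p$ as $g\to\infty$, then
$\liminf g^{-1}E_{g^{3/2}\mathsf p_g}\ge\cE(\mathsf p)$. For a suitable choice of
$\mathsf p_g\to\mathsf p$, the limit exists and equals $\cE(\mathsf p)$.
\end{lemma}

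\begin{proof}
Let $\mathbf H=\bK-L(0)$ be the Hamiltonian in the laboratory frame. Step 1 of Lemma
\ref{L:BO} shows that for tempered $\Psi$
\begin{equation}\label{lead}
\la\mathbf H\ra_\Psi=\la K_F(b)+H^0\ra_\Psi+O(g^{1/2}).
\end{equation}
For the lower bound we may assume $E_P=O(g)$, where $P=g^{3/2}\mathsf p_g$. Apply Lemma
\ref{L:loc} to a vector in $\{H_P\le E_P+1\}$. By (Q1),
\[
K_F(b)+H^0\ge g\lambda_0(b)+g\mathcal Q(\ve q,b)-C\ge g\cE(-\ve q)-C .
\]
Temperedness gives $(\ve q+\mathsf p)\Psi\to0$, and the lower bound follows.

For the upper bound, choose an even field $A_1\in L^2$ with Fourier support in
$|k|\le\Lambda$ and $A_1[0]=-\mathsf p$, and a vector $B_1$, that nearly attain
$\cE(\mathsf p)$. Let $\Psi$ be the product of the ground state of
$\mathsf h(B_1,\sj(A_1))$, a fixed narrow wave packet at $B_1$, and the coherent state with
mean field $g^{1/2}A_1$. It is tempered with $\bar q=-g^{1/2}\mathsf p$. By \eqref{lead},
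$\limsup g^{-1}\la\mathbf H\ra_\Psi$ exceeds $\cE(\mathsf p)$ by as little as we wish. By
\eqref{qP}, $\|(\bP-g^{3/2}\mathsf p)\Psi\|=O(g)$. As $\mathbf H\ge0$, some fiber with
$|P-g^{3/2}\mathsf p|\le g^{5/4}$ has $E_P\le(1+o(1))\la\mathbf H\ra_\Psi$. A diagonal
argument completes the proof.
\end{proof}

\begin{lemma}\label{L:kink}
For large $\Lambda$, the function $\cE$ is not convex.
\end{lemma}

\begin{proof}
The function $\lambda_0$ does not depend on $\Lambda$. By scaling,
$\mathcal Q_\Lambda(t,b)=\Lambda^{-2}\mathcal Q_1(\Lambda^2t,b)$. The form
$\mathcal Q_1(\mathbf e_3,\cdot)$ is minimal at a multiple of $\sj(\omega^{-2}u_3)$. This
field is not a gradient, since $\curl\curl\omega^{-2}u_3=u_3$.

Adding a gradient to $b$ does not change $\lambda_0$, so we may minimize over gradients
first. On the third axis, with a suitable linear parameter $t$, the function $\cE$ then
takes the form $c'\Lambda^{-2}t^2+f(t)$, where
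\[
f(t)=\inf_b\big(\Lambda^{-2}\|b-tb_1\|^2+\lambda_0(b)\big),\qquad\|b_1\|=1 .
\]
Here $b$ runs through $\mathcal P$ modulo gradients. The Euclidean norm and the vector
$b_1$ do not depend on $\Lambda$.

We have $\lambda_0(0)=\frac32$. By Lemma \ref{L:fast}(a), $\lambda_0(b)\ge\frac32+c$ for
$\|b\|\ge1$. A trial function of width $(1+\|b\|)^{-1/3}$ gives
$\lambda_0(b)\le C(1+\|b\|)^{2/3}$. Consider the strip $1\le\la b,b_1\ra\le2$. If
$|t|\le c\Lambda^2/4$, then $b=0$ does at least as well as any point of the strip. If
$|t|\ge C'\Lambda^{3/2}$, then $b=tb_1$ does. For large $\Lambda$ one of these cases
always applies. Thus $f=\min(f_1,f_2)$, where $f_1$ and $f_2$ are the infima over
$\la b,b_1\ra\le1$ and over $\la b,b_1\ra\ge2$.

Both functions $f_i-\Lambda^{-2}t^2$ are concave. Their slopes are at least
$-2\Lambda^{-2}$ for $i=1$, and at most $-4\Lambda^{-2}$ for $i=2$. So $f_1-f_2$ increases
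through zero at exactly one point. There the slope of $f$ drops by at least
$2\Lambda^{-2}$.
\end{proof}

By Lemma \ref{L:kink} there are $\mathsf p,\mathsf p'$ with
$2\cE(\frac12(\mathsf p+\mathsf p'))>\cE(\mathsf p)+\cE(\mathsf p')$. Approximate
$\mathsf p$ and $\mathsf p'$ as in the second part of Lemma \ref{L:Gamma}, and apply the
first part to the midpoints. For all large $g$, the function $E$ then violates midpoint
convexity in a ball of radius $Cg^{3/2}$.

It remains to bound the velocity. Suppose $E_P\le C_0g$, and let $\phi$ lie in a small
spectral subspace at the bottom of $H_P$. Test $H_{P\pm t}$ with $e^{\mp it\cdot Y}\phi$. By
\eqref{Y} and Lemma \ref{L:mom},
\[
E_{P+t}+E_{P-t}-2E_P\le Cg^{-2}t^2\qquad\text{for all }t .
\]
Taking $P=0$ shows that $0\le E\le Cg$ on any ball of radius $O(g^{3/2})$. On such a ball
$E_P-Cg^{-2}P^2$ is therefore concave and of size $O(g)$. Hence $E$ has Lipschitz constant
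$O(g^{-1/2})=O(\alpha^{-1/4})$ on the ball of half the radius. \qed

\end{document}
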